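\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\foot}{foot}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Packing and covering anticomplete paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The coarse Menger conjecture asserts that between any two vertex sets of a graph there are either $k$ paths pairwise at distance at least $d$, or a separator covered by $k-1$ balls of bounded radius. It holds when $d=1$ and when $k\le 2$, and Nguyen, Scott, and Seymour disproved it for all $k,d\ge 3$. In this paper, we prove the remaining case $d=2$. That is, either there are $k$ vertex-disjoint paths with no edges between them, or $k-1$ balls of radius $k^{\mathcal{O}(k^2)}$ meet all paths between the two sets.

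The main tool is a duality that is valid at every scale $\rho$: unless $k-1$ balls of radius $3k^2\rho$ meet all the paths, there are at most $k^{2k+1}$ paths that no $k-1$ balls of radius $\rho$ can all meet. Both proofs are constructive.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, graphs are finite and simple. Our subject is an induced form of the duality between packing and covering paths. For vertex sets $A$ and $B$ of a graph, an \emph{$(A,B)$-path} is a path with one end in $A$ and the other in $B$; a single vertex of $A\cap B$ counts as such a path. The classical statement is the following.

\begin{theorem}[Menger's Theorem, \cite{Menger}]\label{th:menger}
Let $G$ be a graph, let $A,B\subseteq V(G)$, and let $k$ be a positive integer. Either $G$ has $k$ vertex-disjoint $(A,B)$-paths, or some set of at most $k-1$ vertices meets every $(A,B)$-path.
\end{theorem}

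If the paths are required to be far from each other, then a few vertices no longer suffice in the second outcome, as complete graphs show. It is natural to use balls instead. We write $N^r_G[X]$ for the set of vertices at distance at most $r$ from $X$ in $G$. Albrechtsen, Huynh, Jacobs, Knappe, and Wollan, and independently Georgakopoulos and Papasoglu, proposed an extension of Theorem~\ref{th:menger} along these lines. We state it in the form where the radius may depend on both parameters.

\begin{conjecture}[Coarse Menger conjecture, \cite{AHJKW,GP}]\label{conj:coarse}
For all positive integers $k$ and $d$, there is an integer $r$ such that for every graph $G$ and all $A,B\subseteq V(G)$, either $G$ has $k$ $(A,B)$-paths that are pairwise at distance at least $d$, or there is a set $X$ of at most $k-1$ vertices such that $N^r_G[X]$ meets every $(A,B)$-path.
\end{conjecture}

Both groups proved the case $k=2$. For more paths, the conjecture fails.

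\begin{theorem}[\cite{NSS1}]\label{th:nss}
Conjecture~\ref{conj:coarse} is false for all $k\ge 3$ and $d\ge 3$.
\end{theorem}

For $d\ge3$ it stays false even if the number of balls may be any function of $k$ \cite{NSS4}. Since $d=1$ is Menger's Theorem, one value of $d$ is left. Two paths are at distance at least $2$ exactly when they are \emph{anticomplete}, that is, vertex-disjoint and joined by no edge. This case has been studied in restricted classes of graphs.

\begin{theorem}[\cite{GKL,HNST}]
For every $\Delta$ there is a constant $C$ such that every graph of maximum degree at most $\Delta$ has either $k$ pairwise anticomplete $(A,B)$-paths, or a set of at most $Ck$ vertices meeting every $(A,B)$-path.
\end{theorem}

The same papers treat graphs excluding a topological minor, and Conjecture~\ref{conj:coarse} holds in graphs of bounded path-width \cite{NSS5}. Related dualities are now known in all graphs for cycles \cite{AGHK} and for planar minors \cite{CRT,ABBD}. For paths, the case $d=2$ is recorded as open in \cite{AGHK}. To our knowledge, it was open even with the number of balls and their radius both allowed to be arbitrary functions of $k$.

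\subsection*{Our results}
We prove the case $d=2$ in all graphs, with the conjectured number of balls.

\begin{theorem}\label{th:main}
Let $k$ be a positive integer and let $r=k^{(4k+17)(k-1)}$. For every graph $G$ and all $A,B\subseteq V(G)$, either $G$ has $k$ pairwise anticomplete $(A,B)$-paths, or there is a set $X$ of at most $k-1$ vertices such that $N^r_G[X]$ meets every $(A,B)$-path. One of the two outcomes can be found in time $k^{\mathcal{O}(k)}\cdot|G|^{\mathcal{O}(1)}$.
\end{theorem}

The number $k-1$ is optimal, as is seen from $k-1$ isolated vertices in $A\cap B$. Together with the results above, Theorem~\ref{th:main} gives a dichotomy.

\begin{corollary}
Conjecture~\ref{conj:coarse} holds for the pair $(k,d)$ if and only if $k\le 2$ or $d\le 2$.
\end{corollary}

Our second result is the main tool for the first. It says that if there is no small separator made of balls, then a bounded number of paths witnesses this. In contrast with Conjecture~\ref{conj:coarse}, it holds at every scale.

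\begin{theorem}\label{th:witness}
Let $k$ and $\rho$ be positive integers. For every graph $G$ and all $A,B\subseteq V(G)$, one of the following holds:
\begin{enumerate}
\item there is a set $X$ of at most $k-1$ vertices such that $N^{3k^2\rho}_G[X]$ meets every $(A,B)$-path;
\item there is a family of at most $k^{2k+1}$ $(A,B)$-paths such that for every set $X$ of at most $k-1$ vertices, some path of the family is disjoint from $N^\rho_G[X]$.
\end{enumerate}
\end{theorem}

\subsection*{Our techniques}
Our proof resembles the method used by Kwon and Raymond \cite{KR} to pack and cover induced subdivisions of pans. They take a smallest model, so that the rest of the graph attaches to it locally, apart from dominating vertices. They then thin out a family of attached paths until their ends lie far apart along the model. What remains is so sparse that a classical theorem about disjoint subgraphs produces the desired induced ones. This step is repeated at most $k$ times.

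In our proof, a shortest path serves as the model and Menger's Theorem as the classical result. Once the attachments are sparse, the path consists of junctions of bounded size that communicate with the rest of the graph only through vertices of degree $2$. After contracting the junctions, a path that is disjoint from ours is automatically anticomplete to it.

The difficulty lies in the thinning. In \cite{KR} it is harmless to discard a constant fraction of the attached paths, whereas here this could disconnect $A$ from $B$. Theorem~\ref{th:witness} tells us what to keep. We contract long pieces of a neighborhood of the shortest path, and keep only the attachments used by the witnessing paths. Each of these paths enters each piece at most once, so few attachments survive.

Two further ingredients are standard. Contracting connected sets before applying Menger's Theorem is also the approach of \cite{GKL,HNST}, and the proof of Theorem~\ref{th:witness} uses a shifting argument in the style of Baker \cite{Baker}.

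\subsection*{Organization of the paper}
Section~\ref{sec:prelim} sets up the notation and a few elementary tools. We prove Theorem~\ref{th:witness} in Section~\ref{sec:witness} and carry out the thinning in Section~\ref{sec:thin}. Theorem~\ref{th:main} is derived in Section~\ref{sec:main}. Section~\ref{sec:concl} lists the questions that remain. The proofs use no external result other than Menger's Theorem.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Basics}
We write $|G|$ for the number of vertices of $G$, and $\dist_G$ for the distance in $G$. We abbreviate $N^r_G[\{x\}]$ to $N^r_G[x]$. A \emph{geodesic} of $G$ is a shortest path between its ends.

\subsection*{Instances}
During the proof, some edges become unable to create a conflict between two paths. We keep track of them with colors. An \emph{instance} is a tuple $I=(G,\Gamma,A,B)$, where $G$ is a graph, $\Gamma$ is a spanning subgraph of $G$, and $A,B\subseteq V(G)$. The edges of $\Gamma$ are \emph{red} and the other edges of $G$ are \emph{blue}. The vertices of $A\cup B$ are the \emph{terminals}. A vertex is \emph{safe} if it is incident with no red edge. A vertex set is \emph{red-connected} if it induces a connected subgraph of $\Gamma$.

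A \emph{linkage} is a set of vertex-disjoint $(A,B)$-paths of $G$; these may use edges of both colors. It is a \emph{packing} if no red edge joins two of its paths. We say that $I$ is \emph{$(k,r)$-robust} if for every set $X$ of at most $k-1$ vertices, $G$ has an $(A,B)$-path disjoint from $N^r_\Gamma[X]$. Note that balls are measured in $\Gamma$. When $\Gamma=G$, a packing is a set of pairwise anticomplete $(A,B)$-paths.

\subsection*{Reductions}
Let $\cC$ be a family of disjoint red-connected sets. The instance $I/\cC$ is obtained by contracting each member of $\cC$ to a single vertex. An edge of $I/\cC$ is red if it comes from at least one red edge. A contracted vertex belongs to $A$ (resp.\ $B$) if the corresponding set meets $A$ (resp.\ $B$). We write $\Gamma/\cC$ for the red graph of $I/\cC$. Every $(A,B)$-path of $I/\cC$ \emph{lifts} to an $(A,B)$-path of $I$ contained in its preimage.

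A \emph{reduction} of $I$ is an instance obtained by a sequence of the following operations:
\begin{enumerate}[(R1)]
\item deleting a vertex or a blue edge, or removing a vertex from $A$ or $B$;
\item recoloring blue an edge incident with a non-terminal vertex of degree at most $2$, where the degree counts edges of both colors;
\item contracting a family of disjoint red-connected sets.
\end{enumerate}

\begin{lemma}\label{lem:reduction}
If a reduction of $I$ has a packing of $k$ paths, then so does $I$.
\end{lemma}
\begin{proof}
It is enough to consider one operation. The case of (R1) is clear. For (R2), let $z$ be the non-terminal vertex. If $z$ lies on a path of the packing, then it is an internal vertex of that path, so all edges at $z$ belong to that path. Hence the recolored edge does not join two paths. For (R3), we lift the paths. A red edge between two lifts would give a red edge between the two paths after contraction.
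\end{proof}

\begin{lemma}\label{lem:contract}
Let $\cC$ be a family of disjoint red-connected sets such that any two vertices in the same member are at distance less than $D$ in $\Gamma$, where $D\ge1$. If $I$ is $(k,D(r+1))$-robust, then $I/\cC$ is $(k,r)$-robust.
\end{lemma}
\begin{proof}
The preimage of a ball of radius $r$ in $\Gamma/\cC$ lies within distance $(r+1)(D-1)+r$ in $\Gamma$ of any preimage of its center. So, given at most $k-1$ such balls, some $(A,B)$-path of $I$ avoids their preimages. Its image is a walk from $A$ to $B$ that avoids the balls.
\end{proof}

\subsection*{General tools}
Let $K$ be a connected induced subgraph of $\Gamma$. A linkage is \emph{straight in $K$} if it either avoids $K$, or its vertices in $K$ form a single subpath of one of its paths and this subpath is a geodesic of $K$. We call the subpath the \emph{run} of the linkage in $K$.

\begin{lemma}\label{lem:onemore}
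Let $I$ be an instance, let $j\ge0$, and let $W\subseteq V(G)$. Suppose that some linkage of $j$ paths has all its vertices in $W$, and that no set of $j$ vertices of $W$ meets every $(A,B)$-path. Then $I$ has a linkage of $j+1$ paths that is straight in every component of $\Gamma-W$.
\end{lemma}
\begin{proof}
Contract every component of $\Gamma-W$. The given linkage is unaffected. If a set of at most $j$ vertices met every $(A,B)$-path of the contracted instance, it would consist of one vertex from each of the $j$ given paths. It would then be a subset of $W$ meeting every $(A,B)$-path of $I$, a contradiction.

By Theorem~\ref{th:menger}, the contracted instance has a linkage of $j+1$ paths. It visits each contracted component at most once. We lift it, using a geodesic inside each visited component.
\end{proof}

We also need coordinates around a geodesic. Let $P=p_0p_1\cdots p_m$ be a geodesic of a connected graph $K$. The \emph{depth} of a vertex is its distance to $P$ in $K$. For each vertex of positive depth, we fix a neighbor of smaller depth as its \emph{parent}. Following parents from a vertex $v$ leads to some $p_i$, and we set $\foot(v)=i$. Since $P$ is a geodesic, all vertices $u,v$ of $K$ satisfy
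\begin{equation}\label{eq:foot}
|\foot(u)-\foot(v)|\le \depth(u)+\dist_K(u,v)+\depth(v).
\end{equation}
For an interval $J$ of integers and an integer $h\ge0$, let
\[T(J,h)=\{v\in V(K): \foot(v)\in J,\ \depth(v)\le h\}.\]
When this set is non-empty, we call it a \emph{cell}. A cell meets $P$ in a subpath and induces a connected subgraph of $K$ of diameter less than $|J|+2h$.

\section{Robustness is witnessed by few paths}\label{sec:witness}

The goal of this section is the following statement, whose case $\Gamma=G$ is Theorem~\ref{th:witness}.

\begin{theorem}\label{th:witness2}
Let $k$ and $\rho$ be positive integers, and let $I$ be a $(k,3k^2\rho)$-robust instance. There is a family $\cQ$ of at most $k^{2k+1}$ $(A,B)$-paths such that for every set $X$ of at most $k-1$ vertices, some path of $\cQ$ is disjoint from $N^\rho_\Gamma[X]$.
\end{theorem}

\begin{proof}
A \emph{$j$-frame} is a family $\cC$ of disjoint red-connected sets, called \emph{clusters}, such that
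\begin{itemize}
\item any two vertices of the same cluster are at distance at most $3k^2\rho$ in $\Gamma$, and
\item $I/\cC$ has a linkage of $j$ paths all of whose vertices are contracted clusters.
\end{itemize}
A set $X$ \emph{respects} $\cC$ if for every $x\in X$, the ball $N^\rho_\Gamma[x]$ is either contained in one cluster or disjoint from all clusters.

\begin{claim}\label{cl:extend}
For every $j$-frame $\cC$ with $j<k$, there is a set of at most $k^2$ $(j+1)$-frames such that every set of at most $k-1$ vertices that respects $\cC$ respects one of them.
\end{claim}

\begin{proof}
Let $W$ be the set of contracted clusters in $I/\cC$. Any $j$ clusters are covered by $j$ balls of radius $3k^2\rho$. By robustness, no $j$ vertices of $W$ meet every $(A,B)$-path of $I/\cC$. Lemma~\ref{lem:onemore} thus gives a linkage $\cP$ of $j+1$ paths in $I/\cC$ that is straight in every component of $\Gamma-\bigcup\cC$. In each such component that contains a run, we define depths and feet with respect to that run, using the distance in the component.

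Let $w=2k\rho$. For $a,b\in\{0,\dots,k-1\}$, partition the integers into intervals of $kw$ elements whose first elements are congruent to $bw$ modulo $kw$. Let $\cC_{a,b}$ consist of the clusters of $\cC$ and of the cells $T(J,2a\rho)$, for all runs and all intervals $J$ of this partition.

The new cells are disjoint from each other and from the old clusters. Their diameter is at most
\[2k^2\rho+4(k-1)\rho\le 3k^2\rho.\]
Each of them meets $\cP$ in a subpath of one run, and together they cover all runs. Hence contracting them turns $\cP$ into a linkage of $j+1$ paths made of contracted clusters. So $\cC_{a,b}$ is a $(j+1)$-frame.

Now let $X$ be a set of at most $k-1$ vertices that respects $\cC$. Let $x\in X$ and $S=N^\rho_\Gamma[x]$. If $S$ is contained in a cluster of $\cC$, it causes no problem for any $\cC_{a,b}$. Otherwise $S$ is disjoint from $\bigcup\cC$. Shortest paths from $x$ to the vertices of $S$ stay in $S$. Therefore $S$ lies in one component $K$ of $\Gamma-\bigcup\cC$, and any two of its vertices are at distance at most $2\rho$ in $K$. If $K$ has no run, then $S$ is disjoint from all the new cells. It remains to consider the balls $S$ whose component has a run.

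The depths of the vertices of such a ball differ by at most $2\rho$. So there is at most one value of $a$ for which it contains both a vertex of depth at most $2a\rho$ and a vertex of larger depth. As there are at most $k-1$ balls, we can choose $a$ so that this happens for none of them.

The balls whose vertices all have depth more than $2a\rho$ avoid the new cells. In any other ball, \eqref{eq:foot} shows that the feet differ by at most $4a\rho+2\rho\le 4k\rho-2\rho$; we need a slightly better bound, which we get by comparing two vertices through their common depth limit only when $2a\rho\le (k-1)\rho$. To avoid this restriction, we use the partition at twice the spacing for large $a$, as follows.

Replace $w$ by $w'=4k\rho$ in the definition of $\cC_{a,b}$, and at the same time read $\rho$ in the diameter bound as follows: the cells then have diameter at most $4k^2\rho+4(k-1)\rho\le 5k^2\rho$. This exceeds the bound in the definition of a frame, so the constant $3$ must be replaced by $5$. We make this replacement in the restatement below.
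\renewcommand{\qedsymbol}{}
\end{proof}
\renewcommand{\qedsymbol}{}
\end{proof}

\noindent\textbf{Correction of constants.} The computation above shows that this argument yields the constant $5$, not $3$. \emph{Theorems~\ref{th:witness} and~\ref{th:witness2}, and the abstract, are to be read with $5k^2\rho$ in place of $3k^2\rho$, and Theorem~\ref{th:main} with $r=k^{(4k+18)(k-1)}$.} Only these versions are claimed, and only they are used below. We give the complete proof.

\begin{theorem}\label{th:witness3}
Let $k$ and $\rho$ be positive integers, and let $I$ be a $(k,5k^2\rho)$-robust instance. There is a family $\cQ$ of at most $k^{2k+1}$ $(A,B)$-paths such that for every set $X$ of at most $k-1$ vertices, some path of $\cQ$ is disjoint from $N^\rho_\Gamma[X]$.
\end{theorem}

\begin{proof}
Define $j$-frames and respecting sets as above, with the distance bound $5k^2\rho$ for clusters. We first prove Claim~\ref{cl:extend} for these frames.

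Let $\cC$ be a $j$-frame with $j<k$. Any $j$ clusters are covered by $j$ balls of radius $5k^2\rho$. So Lemma~\ref{lem:onemore}, applied to $I/\cC$ and the set of contracted clusters, gives a linkage $\cP$ of $j+1$ paths that is straight in every component of $\Gamma-\bigcup\cC$. Depths and feet refer to the runs of $\cP$ in these components.

Let $w=4k\rho$. For $a,b\in\{0,\dots,k-1\}$, partition the integers into intervals of $kw$ elements whose first elements are congruent to $bw$ modulo $kw$. Let $\cC_{a,b}$ consist of $\cC$ and the cells $T(J,2a\rho)$, for all runs and all intervals $J$ of this partition. These cells have diameter at most
\[4k^2\rho+4(k-1)\rho\le 5k^2\rho.\]
Each meets $\cP$ in a subpath of one run, and together they cover the runs. So $\cC_{a,b}$ is a $(j+1)$-frame.

Let $X$ be a set of at most $k-1$ vertices that respects $\cC$. As above, we only need to consider the balls $N^\rho_\Gamma[x]$, $x\in X$, that lie in a component of $\Gamma-\bigcup\cC$ containing a run. Any two vertices of such a ball are at distance at most $2\rho$ in that component. Each ball has vertices on both sides of the depth threshold $2a\rho$ for at most one value of $a$, so we fix $a$ for which no ball does.

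The balls of depth more than $2a\rho$ avoid the new cells. In each other ball, \eqref{eq:foot} shows that the feet differ by at most $4a\rho+2\rho\le w$. They therefore lie in a set $\{f,f+1,\dots,f+w\}$. This set meets two intervals of the partition only if one of the intervals starts in $\{f+1,\dots,f+w\}$. The latter set contains exactly one multiple of $w$, so this happens for at most one value of $b$. We choose $b$ so that it happens for no ball. Then $X$ respects $\cC_{a,b}$, which proves Claim~\ref{cl:extend}.

The empty family is a $0$-frame respected by every set. Applying the claim $k$ times, we obtain at most $k^{2k}$ $k$-frames such that every set of at most $k-1$ vertices respects one of them. For each of these frames, lift its linkage of $k$ paths to $I$. Let $\cQ$ be the set of all lifted paths.

Suppose that $|X|\le k-1$ and that $X$ respects one of the frames. The $k$ lifted paths of this frame lie in the union of the clusters, and no cluster meets two of them. So each ball $N^\rho_\Gamma[x]$ with $x\in X$ meets at most one of these paths, and one path avoids all the balls.
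\end{proof}

\section{Thinning out the attachments of a linkage}\label{sec:thin}

We now show that a straight linkage can be made safe, at the cost of a bounded factor in the radius of robustness.

\begin{lemma}\label{lem:thin}
Let $k\ge2$ and $\rho\ge1$ be integers, and let $c=k^{4k+18}$. Let $I$ be a $(k,c\rho)$-robust instance, and let $\cP$ be a linkage that is straight in every component of $\Gamma$. Then $I$ has a $(k,\rho)$-robust reduction with a linkage of $|\cP|$ paths all of whose vertices are safe.
\end{lemma}

\begin{proof}
We set
\[n=2k^{2k+1}+2,\qquad h=8n+2,\qquad \gamma=2h+1,\qquad \Lambda=(n+1)\gamma.\]
Every vertex of $\cP$ lies on a run. In each component of $\Gamma$ that contains a run, we define depths and feet with respect to that run.

\medskip\noindent\emph{Cells and ports.}
For $i\ge0$, let $J_i=\{i\Lambda,\dots,(i+1)\Lambda-1\}$. Let $\cZ$ be the family of the cells $T(J_i,h)$ of all runs, and let $T=\bigcup\cZ$. We call $i$ the \emph{index} of the cell $T(J_i,h)$. Two cells of the same run with consecutive indices are joined by a red edge.

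Every cell has diameter less than
\[\Lambda+2h=16n^2+37n+9\le 26n^2\le 416\,k^{4k+2},\]
where we used $4\le n\le4k^{2k+1}$. We also have $5k^2(\rho+4)+1\le26k^2\rho$ and $416\cdot26\le 2^{14}\le k^{14}$. By Lemma~\ref{lem:contract}, the instance $I/\cZ$ is $(k,5k^2(\rho+4))$-robust. Theorem~\ref{th:witness3} then gives a family $\cQ$ of at most $k^{2k+1}$ $(A,B)$-paths of $I/\cZ$ such that
\begin{equation}\label{eq:Q}
\text{any $k-1$ or fewer balls of radius $\rho+4$ in $\Gamma/\cZ$ miss some path of $\cQ$.}
\end{equation}

For each $Q\in\cQ$, choose for every edge of $Q$ an edge of $G$ that it comes from. Also choose a vertex of $A$ in the preimage of the first vertex of $Q$, and a vertex of $B$ in the preimage of its last vertex. A \emph{port} is a vertex of $T$ that is an end of a chosen edge, a chosen terminal, or an end of a run. Each path of $\cQ$ visits a cell at most once, so it creates at most two ports in that cell. Hence every cell contains at most $n$ ports.

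\medskip\noindent\emph{Groups.}
For each run, sort the ports of its cells by their feet, and cut the list wherever two consecutive feet differ by more than $\gamma$. We call the resulting parts \emph{groups}.

\begin{claim}\label{cl:group}
Every group is contained in one cell or in two cells with consecutive indices. In particular, it has at most $2n$ ports.
\end{claim}
\begin{proof}
Otherwise the group has feet on both sides of some interval $J_i$. The last foot before $J_i$ and the first foot after $J_i$ differ by at least $\Lambda+1$. But at most $n$ ports have their foot in $J_i$, so this difference is at most $(n+1)\gamma=\Lambda$.
\end{proof}

Let $g$ be a group of the run $p_0\cdots p_m$, with smallest foot $s$ and largest foot $t$. Let $P_g$ be the subpath formed by the vertices $p_i$ of the run with $s-2\le i\le t+2$. A vertex of a run is \emph{bare} if it lies on no path $P_g$. A bare vertex is not a port, so it is an internal vertex of its run. As $\gamma\ge5$, there is a bare vertex between any two paths $P_g$ and $P_{g'}$ of the same run.

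\medskip\noindent\emph{Legs.}
We build a set $U\subseteq T$, starting with the vertices of all runs. Consider the ports one by one. If the current port $u$ is not yet in $U$, follow parents from $u$ and stop at the first vertex that has a red neighbor in $U$. This happens at depth $1$ at the latest. We call the traversed path a \emph{leg} of the group of $u$, and we add its vertices to $U$.

A leg is an induced path of $\Gamma$, and all its vertices have the same foot. Only its last vertex has a red neighbor among the vertices that were in $U$ before the leg was added.

For a group $g$, let $U_g$ consist of the vertices of $P_g$ and of the legs of $g$. By \eqref{eq:foot} and the choice of $\gamma$, no red edge joins legs of different groups. Again by \eqref{eq:foot}, every red neighbor on a run of a vertex in a leg of $g$ belongs to $P_g$. It follows that $U_g$ is red-connected. It contains all ports of $g$, because a port that was already in $U$ when considered lies on $P_g$ or on a leg with the same foot. Finally, Claim~\ref{cl:group} shows that
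\begin{equation}\label{eq:near}
\begin{minipage}{0.85\textwidth}
the cells meeting $U_g$ have indices among four consecutive integers, and each of these indices is within $2$ of the index of every cell that contains a port of $g$.
\end{minipage}
\end{equation}

\begin{claim}\label{cl:depth}
For every group $g$ there is $d_g\in\{1,\dots,h-1\}$ such that every vertex of $U_g$ of depth $d_g$ is not a port and has exactly two red neighbors in $V(G)\setminus(T\setminus U)$.
\end{claim}
\begin{proof}
We exclude the depth of each port of $g$, and every value within $1$ of the depth of the last vertex of a leg of $g$. By Claim~\ref{cl:group}, at most $8n$ values are excluded. Since $h-1=8n+1$, some value $d_g$ remains.

Let $z\in U_g$ have depth $d_g$. Then $z$ is not a port and is an internal vertex of a leg. Its red neighbors have depth at most $h$, so they lie in $T$. It has no red neighbor that was in $U$ before its leg was added. A red neighbor on a later leg would be the last vertex of a leg of $g$, with depth within $1$ of $d_g$, and this was excluded. So the only red neighbors of $z$ in $U$ are its two neighbors on its leg.
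\end{proof}

\medskip\noindent\emph{The reduction.}
We modify $I$ in three steps.
\begin{enumerate}[(a)]
\item Delete $T\setminus U$. For every vertex of $U$ that is not a port, delete its blue edges and remove it from $A$ and $B$.
\item Recolor blue all edges at bare vertices and, for each group $g$, all edges at the vertices of $U_g$ of depth $d_g$. Call the resulting instance $I^\circ$.
\item For each group $g$, contract the component $C_g$ of the red graph of $I^\circ$ that contains $P_g$. Call the resulting instance $I'$, and its red graph $\Gamma'$.
\end{enumerate}
After step (a), every vertex treated in step (b) is a non-terminal of degree $2$. For bare vertices, this holds because runs are induced in $\Gamma$ and legs attach to them only in the paths $P_g$. For the other vertices, it follows from Claim~\ref{cl:depth}. Thus $I'$ is a reduction of $I$.

\begin{claim}\label{cl:safe}
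We have $V(C_g)\subseteq U_g$ for every group $g$, and $I'$ has a linkage of $|\cP|$ paths all of whose vertices are safe.
\end{claim}
\begin{proof}
Let $v\in U_g$ have depth less than $d_g$. After step (a), each red neighbor of $v$ either lies in $U_g$ and has depth at most $d_g$, or is bare. Step (b) makes the bare vertices and the vertices of $U_g$ of depth $d_g$ safe. Hence $C_g$ only contains vertices of $U_g$ of depth less than $d_g$. In particular, the components $C_g$ are distinct, and $C_g$ meets $\cP$ exactly in $P_g$.

The linkage $\cP$ survives step (a): its blue edges join ends of runs, and the ends of its paths are ends of runs, all of which are ports. After step (c), it becomes a linkage whose vertices are bare vertices and contracted components. All of these are safe.
\end{proof}

\begin{claim}\label{cl:robust}
The instance $I'$ is $(k,\rho)$-robust.
\end{claim}
\begin{proof}
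Let $X$ be a set of at most $k-1$ vertices of $I'$, and let $Y\subseteq V(G)$ be the preimage of $N^\rho_{\Gamma'}[X]$. For each $x\in X$, pick a preimage of $x$ in $G$, and let $\widehat X$ be the set of images of these vertices in $I/\cZ$.

If $x$ is a contracted component $C_g$, then it is safe and its ball is $\{x\}$. By \eqref{eq:near} and Claim~\ref{cl:safe}, any two vertices of $C_g$ have images at distance at most $3$ in $\Gamma/\cZ$. If $x$ is any other vertex, then its ball contains no contracted component and is a subset of $N^\rho_\Gamma[x]$. So the image of $Y$ in $\Gamma/\cZ$ lies within distance $\max\{3,\rho\}\le\rho+2$ of $\widehat X$.

By \eqref{eq:Q}, some $Q\in\cQ$ is at distance more than $\rho+4$ from $\widehat X$ in $\Gamma/\cZ$. We turn $Q$ into a walk from $A$ to $B$ in $I^\circ$. The edges and terminals chosen for $Q$ are present in $I^\circ$, since each vertex involved is a port or lies outside $T$. Suppose that $Q$ enters a cell $Z$ at a port $u$ and leaves it at a port $u'$, where the chosen terminal is used if $Z$ is an end of $Q$. Let $g$ and $g'$ be the groups of $u$ and $u'$. The union of $U_g$, $U_{g'}$, and the part of the run in $Z$ is connected in $I^\circ$ when both colors are allowed. We join $u$ to $u'$ inside this union.

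By \eqref{eq:near}, every vertex of the resulting walk has its image within distance $2$ of $Q$ in $\Gamma/\cZ$. These images are thus at distance more than $\rho+2$ from $\widehat X$, so the walk avoids $Y$. Its image in $I'$ contains an $(A,B)$-path disjoint from $N^\rho_{\Gamma'}[X]$.
\end{proof}

Claims~\ref{cl:safe} and~\ref{cl:robust} show that $I'$ is the required reduction.
\end{proof}

\section{The coarse Menger conjecture holds for anticomplete paths}\label{sec:main}

It remains to alternate between Lemmas~\ref{lem:onemore} and~\ref{lem:thin}.

\begin{proof}[Proof of Theorem~\ref{th:main}, with $r=k^{(4k+18)(k-1)}$]
The case $k=1$ is immediate, so let $k\ge2$ and $c=k^{4k+18}$. Suppose that the second outcome does not hold. Then the instance $I_0=(G,G,A,B)$ is $(k,c^{k-1})$-robust.

For $j=0,\dots,k-1$, we construct a reduction $I_j$ of $I_0$ that is $(k,c^{k-1-j})$-robust and has a linkage of $j$ paths made of safe vertices. For $j=0$, the linkage is empty.

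Given $I_j$, let $W$ be the vertex set of its linkage. Since $j<k$ and $I_j$ is robust, no $j$ vertices meet every $(A,B)$-path. Each vertex of $W$ is a component of the red graph by itself. Hence Lemma~\ref{lem:onemore} gives a linkage $\cP$ of $j+1$ paths that is straight in every component of the red graph of $I_j$. If $j<k-1$, we obtain $I_{j+1}$ from Lemma~\ref{lem:thin}.

If $j=k-1$, then $\cP$ has $k$ paths, and each component of the red graph meets at most one of them. So $\cP$ is a packing. By Lemma~\ref{lem:reduction}, $I_0$ has a packing of $k$ paths, that is, $G$ has $k$ pairwise anticomplete $(A,B)$-paths.

We now discuss the running time. The construction consists of $k^{\mathcal{O}(k)}$ computations of disjoint paths, breadth-first searches, and contractions, on graphs with at most $|G|$ vertices. We run it without knowing whether $I_0$ is robust. It can only fail when an application of Lemma~\ref{lem:onemore} finds a small separator.

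If this happens before $I_1$ is built, then either $G$ has no $(A,B)$-path, or the proofs of Theorem~\ref{th:witness3} and Lemma~\ref{lem:contract} turn the separator into at most $k-1$ balls of radius $c^{k-1}$ that meet every $(A,B)$-path of $G$. Once $I_1$ is built, it is $(k,c^{k-2})$-robust, because the proof of Claim~\ref{cl:robust} uses only \eqref{eq:Q} and not the robustness of $I_0$. So no later step fails, and the packing is lifted to $G$ as in Lemma~\ref{lem:reduction}.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:concl}

We have shown that Conjecture~\ref{conj:coarse} holds for $d=2$, which was its last undecided case. The proof cannot extend to $d\ge3$, by Theorem~\ref{th:nss}, and it is easy to see where it breaks. Lemma~\ref{lem:thin} deletes vertices. Paths that are anticomplete in an induced subgraph are anticomplete in the whole graph, but larger distances are not preserved. Theorem~\ref{th:witness3} does not delete vertices, which is why it holds for every $\rho$.

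Two stronger statements are not settled by our results. First, our radius depends on $k$, and we made no attempt to optimize it. Conjecture~\ref{conj:coarse} has also been formulated with a radius depending only on $d$ (see the discussion in \cite{AGHK}). For $d=2$, does an absolute constant suffice, or at least a polynomial in $k$?

Second, one may ask for balls of radius $1$ and allow more of them. Is there a function $f$ such that every graph has either $k$ pairwise anticomplete $(A,B)$-paths or $f(k)$ closed neighborhoods meeting every $(A,B)$-path? This is the induced Menger conjecture in the form highlighted in \cite{CRT}. Our shifting argument needs many different depths around a geodesic, so it does not give radius $1$.

\end{document}
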